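\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\setlist{topsep=0.4ex,itemsep=0ex,parsep=0.4ex}

\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\cbig}{\chi_{\mathrm{big}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{\textbf{Colorings, Unions and $\eps$-Nets of Geometric Hypergraphs via Hitting Graphs}}
\author{Claude}
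\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the large hyperedges in a hereditary, shrinkable class of hypergraphs are colorable with boundedly many colors if and only if some graph of bounded degeneracy has an edge inside each of them. A bounded fractional chromatic number already forces such a graph, and hence so does a bounded integrality gap for weighted hitting sets. Either the graph can be chosen with bounded maximum degree, in which case hyperedges of size $O(k)$ admit polychromatic $k$-colorings, or the class contains the root-to-leaf paths of all complete trees. This determines the pairs of classes all of whose unions are $2$-colorable. The same method gives planar point sets whose $\eps$-nets for lines have size $\Omega(\eps^{-1}\log\eps^{-1})$, which is tight and was conjectured by Alon.
\end{abstract}

\section{Introduction}

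A family $\mathcal R$ of ranges, such as disks, strips or quadrants, turns each finite point set $V$ into a hypergraph with hyperedges $V\cap R$ for $R\in\mathcal R$. Deleting points gives another hypergraph of the same kind, and we work with this property abstractly. The \emph{trace} $H[X]$ of a hypergraph $H=(V,\EE)$ on $X\subseteq V$ has vertex set $X$, and its hyperedges are the nonempty sets $E\cap X$ with $E\in\EE$. A \emph{class} is a family of finite hypergraphs closed under isomorphism and traces. It is \emph{shrinkable} if, in each member, every hyperedge of size $i\ge2$ contains one of size $i-1$.

A vertex coloring is \emph{proper} if no hyperedge is monochromatic, and \emph{polychromatic} if every hyperedge receives all colors. Only large hyperedges will matter, so let $H_{\ge m}$ consist of the hyperedges of $H$ of size at least $m$. For a class $\FF$, let $\cbig(\FF)$ be the least $r$ such that, for some $m$, all $H_{\ge m}$ with $H\in\FF$ are properly $r$-colorable. Let $m_\FF(k)$ be the least $m$ such that all of them have a polychromatic $k$-coloring. Both parameters may be infinite. The \emph{union} $\FF\vee\GG$ of two classes consists of all hypergraphs $(V,\EE\cup\EE')$ with $(V,\EE)\in\FF$ and $(V,\EE')\in\GG$.

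\begin{quest}\label{quest}
Which classes have $\cbig<\infty$? When is $m_\FF(k)=O(k)$, and when is $m_{\FF\vee\GG}(2)<\infty$?
\end{quest}

These questions come from the decomposition of multiple coverings. They have mostly been answered one range family at a time; see the survey~\cite{survey}.

\subsection{Related Work}

Call a graph $G$ on $V$ an \emph{$m$-hitting graph} of $H=(V,\EE)$ if every hyperedge of size $m$ contains both ends of an edge of $G$. Many positive results rest on a sparse graph of this kind, or on a close relative.

\begin{itemize}
\item For disks, the Delaunay graph is a planar hitting graph, so four colors suffice. Sparse graphs give colorings~\cite{Smo07} and small $\eps$-nets~\cite{PR08} for many other ranges.
\item Chekan and Ueckerdt~\cite{CU} color the union of two hypergraphs polychromatically when both have \emph{hitting $k$-cliques}. For $k=2$ this means a hitting graph that is a matching.
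\item Linear bounds on $m_\FF(k)$ hold for halfplanes~\cite{SY12} and for axis-parallel strips in any dimension~\cite{PU24}, among others. It is conjectured that $m_\FF(2)<\infty$ implies $m_\FF(k)<\infty$ for every class, and a linear bound is considered possible~\cite{survey,CU,PU24}.
\end{itemize}

Negative results have come from special constructions. Let $T_s$ be the complete $s$-ary tree with $s$ levels. Let $P_s$ be the hypergraph on its vertices whose hyperedges are the root-to-leaf paths.

\begin{itemize}
\item Adding to $P_s$ the set of children of each inner vertex gives the \emph{$s$-ary tree hypergraph} of Pach, Tardos and T\'oth~\cite{PTT}, which is not $2$-colorable. Iterated versions need more colors~\cite{AKP20}.
\item Quadrants realize every $P_s$. Chekan and Ueckerdt~\cite{CU} deduce that quadrants have no hitting $2$-cliques, and that they cannot be $2$-colored together with diagonal strips. They also show that bottomless rectangles cannot be $2$-colored together with horizontal strips.
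\end{itemize}

Colorings are closely related to small hitting sets. The \emph{integrality gap} of a class is the supremum of the ratio between the minimum weight of a hitting set and that of a fractional hitting set. The supremum is over all sets of hyperedges of members of the class, and all nonnegative vertex weights. P\'alv\"olgyi proves the following for $r=2$ and states the general case as an adaptation of that proof. Our proofs do not use it.

\begin{thm}[P\'alv\"olgyi~\cite{Pal26}]\label{thm:pal}
If $H_{\ge h}$ is properly $r$-colorable for all $H\in\FF$, then the integrality gap of $\FF$ is at most $C_rh$, where $C_r$ depends only on $r$.
\end{thm}

Finally, an \emph{$\eps$-net} of a point set $P$ is a subset of $P$ that meets every range containing at least $\eps|P|$ points of $P$. Nets of size $O(\eps^{-1}\log\eps^{-1})$ exist whenever the VC-dimension is bounded~\cite{HW87}, and this is tight for halfspaces in $\RR^4$~\cite{PT13}. Alon~\cite{Alo12} proved a slightly superlinear lower bound for lines in the plane, and conjectured that the general upper bound is tight there too. Improving on Balogh and Solymosi~\cite{BSol}, Balogh and Samotij~\cite{BSam} obtained $\eps^{-1}(\log\eps^{-1})^{1/2-o(1)}$, which is the best earlier bound known to us.

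\subsection{Our Results}

In Section~\ref{sec:general} we show that a sparse hitting graph is the only possible reason for colorability. For a shrinkable class, it is equivalent that the large hyperedges have bounded fractional chromatic number, bounded chromatic number, bounded list chromatic number, or hitting graphs of bounded degeneracy (Corollary~\ref{cor:equiv}). This answers the first part of Question~\ref{quest} and gives the converse of Theorem~\ref{thm:pal}. It is essential that the size threshold may increase: for graphs, Kneser graphs and complete bipartite graphs separate the three chromatic numbers.

In Section~\ref{sec:unions} we prove that a shrinkable class with $\cbig<\infty$ either contains every $P_s$ or has hitting graphs of bounded maximum degree (Theorem~\ref{thm:dichotomy}). In the second case $m_\FF(k)=O(k)$ (Theorem~\ref{thm:linear}), even though we do not assume $2$-colorability. This settles the last part of Question~\ref{quest} for shrinkable classes. The union of two $2$-colorable classes fails to be $2$-colorable only if one supplies the paths and the other the sibling sets of all tree hypergraphs. In every other case, taking the union raises the threshold by $O(k)$ (Theorem~\ref{thm:union}). We do not decide whether $m_\FF(k)$ is linear for all $2$-colorable classes that contain every $P_s$.

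In Section~\ref{sec:lines} we apply the main lemma to points and lines and prove Alon's conjecture (Theorem~\ref{thm:lines}).

\paragraph{Assumptions and Notation.}
A class \emph{contains} a hypergraph $K$ if some member has vertex set $V(K)$ and has all hyperedges of $K$, possibly among others. A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors. A digraph of maximum out-degree $D$ has a $2D$-degenerate underlying graph, and we call the digraph $m$-hitting if that graph is. In a shrinkable class, an $m$-hitting graph has an edge in every hyperedge of size at least $m$.

We use three standard tools~\cite{AS,HW87}. The first is the symmetric Lov\'asz Local Lemma. The other two concern hypergraphs of VC-dimension at most $\delta$. Such a hypergraph induces at most $(n+1)^\delta$ different sets on any $n$ vertices (Sauer--Shelah lemma). For every probability measure on its vertices and every $0<\eps\le1/2$, some $O(\delta\eps^{-1}\log(\delta/\eps))$ vertices in the support meet all hyperedges of measure at least $\eps$ ($\eps$-net theorem).

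\section{Hitting Graphs for Colorable Classes}\label{sec:general}

We start from a weak form of colorability.

\begin{definition}
Let $q\ge1$ and $h\ge2$ be integers. A hypergraph $H=(V,\EE)$ is \emph{$(q,h)$-tame} if for every $X\subseteq V$ there is a random set $I_X\subseteq X$ that contains no hyperedge of $H[X]_{\ge h}$ and satisfies $\Pr[v\in I_X]\ge1/q$ for all $v\in X$.
\end{definition}

In other words, every $H[X]_{\ge h}$ has fractional chromatic number at most $q$. Traces of tame hypergraphs are tame with the same parameters.

The sets $I_X$ for different $X$ need not be related in any way. The next lemma lets us compare them nevertheless. It is a matching form of Pajor's lemma~\cite{Paj85}, and its proof is close to Smolensky's proof of the Sauer--Shelah lemma~\cite{Smo97}.

\begin{lem}\label{lem:matching}
Let a set $I_X\subseteq X$ be given for every subset $X$ of a finite set $V$. Then there is a bijection $Y\mapsto X(Y)$ of $2^V$ such that $Y\cap X(Y)=I_{X(Y)}$ for all $Y$.
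\end{lem}

\begin{proof}
Encode $Y$ by its indicator vector $y\in\{0,1\}^V$. The indicator function of the condition $Y\cap X=I_X$ is
\[
\prod_{v\in I_X}y_v\prod_{v\in X\setminus I_X}(1-y_v).
\]
It equals $\pm\prod_{v\in X}y_v$ plus monomials indexed by proper subsets of $X$. Hence these $2^{|V|}$ functions are linearly independent, and the square matrix of their values is nonsingular. A nonzero term in the expansion of its determinant gives the bijection.
\end{proof}

We now attach to each vertex a vector of bounded length, using Fourier analysis on the cube. Extracting a short list from the large Fourier coefficients, as we do afterwards, is a familiar step in hardness of approximation~\cite{Has01}.

\begin{lem}\label{lem:main}
Let $H=(V,\EE)$ be a hypergraph. For each $X\subseteq V$, let $I_X\subseteq X$ be a possibly random set containing no hyperedge of $H[X]_{\ge h}$. Put $\mu_v=\Pr[v\in I_X\mid v\in X]$, where $X$ is a uniformly random subset of $V$. Then there are real numbers $a_v(A)$, for $v\in V$ and $\emptyset\ne A\subseteq V-v$, such that
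\begin{align}
\sum_A a_v(A)^2&\le1&&\text{for all }v\in V,\label{eq:parseval}\\
\sum_{v\in E}\Bigl(\mu_v+\sum_{\emptyset\ne A\subseteq E-v}a_v(A)\Bigr)&\le h-1&&\text{for all }E\in\EE.\label{eq:edge}
\end{align}
\end{lem}

\begin{proof}
Draw all the sets $I_X$ independently, and for each outcome fix a bijection from Lemma~\ref{lem:matching}. For $Y\subseteq V$, let $f_v(Y)\in[0,1]$ be the probability, over the draw, that $v\in I_{X(Y)}$.

For every outcome, a uniformly random $Y$ gives a uniformly random $X(Y)$. So $f_v$ has mean $\mu_v/2$. Since $I_{X(Y)}\subseteq Y$, the function $f_v$ vanishes unless $v\in Y$. Its mean over the sets $Y\ni v$ is therefore $\mu_v$. Let $\sigma_u(Y)=1$ if $u\in Y$ and $\sigma_u(Y)=-1$ otherwise. On the subcube $\{Y:v\in Y\}$ we have a Fourier expansion
\[
f_v(Y)=\mu_v+\sum_{\emptyset\ne A\subseteq V-v}a_v(A)\prod_{u\in A}\sigma_u(Y),
\]
and Parseval's identity gives~\eqref{eq:parseval}.

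Now let $E\in\EE$ and $Y\supseteq E$. For every outcome,
\[
E\cap X(Y)\subseteq Y\cap X(Y)=I_{X(Y)}.
\]
The left side is empty or a hyperedge of $H[X(Y)]$, so it has at most $h-1$ elements. Thus $\sum_{v\in E}f_v(Y)\le h-1$. Average this over all $Y\supseteq E$. The product indexed by $A$ has mean $1$ if $A\subseteq E$ and mean $0$ otherwise, which gives~\eqref{eq:edge}.
\end{proof}

\begin{thm}\label{thm:sparse}
Let $H$ be $(q,h)$-tame and let $t=2qh$. Then $H$ has a $t$-hitting digraph of maximum out-degree at most $q^24^t$.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:main}, noting that $\mu_v\ge1/q$ for all $v$. Whenever $|a_v(A)|\ge2^{-t}/q$, add an arc from $v$ to one element of $A$. By~\eqref{eq:parseval}, at most $q^24^t$ arcs leave each vertex.

Let $E$ be a hyperedge of size $t$. By~\eqref{eq:edge}, some $v\in E$ satisfies
\[
\mu_v+\sum_{\emptyset\ne A\subseteq E-v}a_v(A)\le\frac{h-1}{t}<\frac1{2q}.
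\]
The sum over $A$ is then less than $-1/(2q)$, and it has fewer than $2^{t-1}$ terms. So $|a_v(A)|>2^{-t}/q$ for some nonempty $A\subseteq E-v$. The corresponding arc lies in $E$.
\end{proof}

\begin{cor}\label{cor:equiv}
For a shrinkable class $\FF$ the following are equivalent.
\begin{enumerate}[(i)]
\item There are $q,h$ such that all members of $\FF$ are $(q,h)$-tame.
\item $\cbig(\FF)<\infty$.
\item There are $r,m$ such that $H_{\ge m}$ has list chromatic number at most $r$ for all $H\in\FF$.
\item There are $d,m$ such that every member of $\FF$ has a $d$-degenerate $m$-hitting graph.
\end{enumerate}
Moreover, if $\FF$ has integrality gap at most $C$, where $C\ge1$, then $\cbig(\FF)\le2^{O(C)}$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:sparse} shows that (i) implies (iv). A $d$-degenerate graph can be colored greedily from lists of size $d+1$, so (iv) implies (iii). Clearly (iii) implies (ii). For (ii) implies (i), take a random color class.

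Suppose the gap is at most $C$, and let $h=\lceil2C\rceil$. The constant function $1/h$ is a fractional hitting set of $H[X]_{\ge h}$. So for every weighting of $X$, some hitting set has at most half of the total weight. Its complement has at least half of the weight and contains no hyperedge of $H[X]_{\ge h}$. By the minimax theorem, $H$ is $(2,h)$-tame, and Theorem~\ref{thm:sparse} gives the bound.
\end{proof}

Together with Theorem~\ref{thm:pal}, this says that a shrinkable class has $\cbig<\infty$ exactly when its integrality gap is bounded. Also, out-degrees add under unions. Hence the union of $r$ shrinkable classes of $(q,h)$-tame hypergraphs has $\cbig=O_{q,h}(r)$, whereas the product coloring is exponential in $r$.

The exponential dependence on $h$ cannot be avoided. The following example is a variant of the iterated trees in~\cite{AKP20}.

\begin{thm}\label{thm:tight}
For every $d\ge2$ there is a shrinkable class with $\cbig>d$ whose members are $(2,h)$-tame for $h=\lceil\log_{4/3}(4d)\rceil$.
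\end{thm}

\begin{proof}
Take all hypergraphs with a vertex order in which every nonempty initial segment of a hyperedge is a hyperedge, and every vertex is the last element of at most $d$ hyperedges. These form a shrinkable class, because a hyperedge of a trace that ends in $v$ is the trace of a hyperedge that ends in $v$.

Select each vertex independently with probability $3/4$. Then discard the last vertex of each fully selected hyperedge of size at least $h$. A vertex remains with probability at least $3/4-d(3/4)^h\ge1/2$. This proves tameness.

Given $m$, take as vertices the words of length at most $d(m-1)$ over $\{1,\dots,d\}$, ordered by length with ties broken arbitrarily. For each word $v$ and letter $i$, take the hyperedge
\[
E(v,i)=\{v\}\cup\{u:ui\text{ is a prefix of }v\}.
\]
Its initial segment ending in $u$ is $E(u,i)$, so this hypergraph is in the class. Let $c$ be a $d$-coloring. Start with the empty word $v_0$ and put $v_{j+1}=v_jc(v_j)$. Some color $i$ occurs $m$ times among $v_0,\dots,v_{d(m-1)}$. If $v$ is its $m$-th occurrence, then $E(v,i)$ is monochromatic of size $m$.
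\end{proof}

To pass from hyperedges of size $t$ to larger ones, we use random sampling in the manner of Clarkson and Shor~\cite{CS89}.

\begin{lem}\label{lem:sampling}
Suppose that every trace of $H$ has a $t$-hitting digraph of maximum out-degree at most $D$, and let $0<p\le1$. Then there are weights $x(v,u)\in[0,p^2]$ on the ordered pairs of distinct vertices such that $\sum_ux(v,u)\le pD$ for all $v$, and
\[
\sum_{v,u\in S}x(v,u)\ge\binom{|S|}{t}p^t(1-p)^{|E|-t}
\]
whenever $S$ is a subset of a hyperedge $E$ and $|S|\ge t$. For $S=E$ and $p=t/|E|$, the right side is at least $\eu^{-t}$. If the digraphs are symmetric, then so is $x$.
\end{lem}

\begin{proof}
Let $Z$ contain each vertex independently with probability $p$. Let $x(v,u)$ be the probability that $(v,u)$ is an arc of the digraph of $H[Z]$. This requires $v,u\in Z$, which gives both upper bounds. The right side of the displayed inequality is the probability that $Z\cap E$ is a $t$-subset of $S$, and in that event $S$ contains an arc. Finally, $\binom mt\ge(m/t)^t$ and $(1-t/m)^{m-t}\ge\eu^{-t}$ for $m\ge t$.
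\end{proof}

As a first use, we see that shrinkability is not needed when one size is considered at a time.

\begin{cor}\label{cor:uniform}
If $H$ is $(q,h)$-tame, then for every $m\ge2qh$ it has an $m$-hitting graph of degeneracy $2^{O(qh)}$.
\end{cor}

\begin{proof}
If $X$ is shattered, then $|I_X|\le h-1$, so $|X|\le q(h-1)$. Thus $H$ has VC-dimension less than $qh$. Apply Lemma~\ref{lem:sampling} with $t=2qh$, $D=q^24^t$ and $p=t/m$. Every hyperedge $E$ of size $m$ has a vertex $v$ with
\[
\sum_{u\in E}x(v,u)\ge\frac{\eu^{-t}}m=\eps pD,\qquad\text{where }\eps=\frac{\eu^{-t}}{tD}.
\]
So $E$ has measure at least $\eps$ under the normalization of $x(v,\cdot)$. For each $v$ with $x(v,\cdot)\not\equiv0$, add arcs from $v$ to an $\eps$-net for this measure. The resulting digraph is $m$-hitting and has out-degree $2^{O(qh)}$.
\end{proof}

\section{Polychromatic Colorings for Two Classes}\label{sec:unions}

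Say that a class has \emph{bounded-degree hitting graphs} if, for some $m$ and $\Delta$, every member has an $m$-hitting graph of maximum degree at most $\Delta$. This relaxes the hitting $2$-cliques of~\cite{CU}. We show that the trees used there are the only obstruction to it, and that it is enough for a linear bound.

\subsection{The Case with Large Trees}

\begin{thm}\label{thm:dichotomy}
Let $\FF$ be a shrinkable class with $\cbig(\FF)<\infty$. Then exactly one of the following holds: $\FF$ contains $P_s$ for every $s$, or $\FF$ has bounded-degree hitting graphs.
\end{thm}

\begin{proof}
Suppose both hold, with parameters $m$ and $\Delta$. Take $s>m(\Delta+1)$ and restrict a member containing $P_s$ to the top $m$ levels of $T_s$. Walk down from the root, always choosing a child that is not adjacent, in the hitting graph of this trace, to any vertex chosen before. We obtain a hyperedge of size $m$ with no edge of the graph, a contradiction.

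Now suppose that $\FF$ does not contain $P_s$, where $s\ge2$. By Theorem~\ref{thm:sparse}, all members have $t$-hitting digraphs of out-degree at most $D$, for some $t$ and $D$. By Ramsey's theorem there is $m\ge t$ such that every graph on $m$ vertices has an independent set of size $t$ or a clique of size $s$. Put
\[
d=2^mt^2D\qquad\text{and}\qquad b=ms^{2s}+1.
\]
We show that every $H\in\FF$ has an $m$-hitting graph of maximum degree at most $2^db+d$.

\emph{Cliques in the hyperedges.}
Apply Lemma~\ref{lem:sampling} with $p=1/2$, and keep the arcs of weight at least $2^{-m}/t^2$. Their underlying graph $G$ is $d$-degenerate. Every $t$-subset of a hyperedge of size $m$ has total weight at least $2^{-m}$, so it contains an edge of $G$. Hence every hyperedge $E$ of size $m$ contains an $s$-clique of $G$. Fix a vertex order in which each vertex has at most $d$ earlier neighbors, and let $\kappa(E)$ list one such clique in increasing order.

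Call the nonempty initial segments of the sequences $\kappa(E)$ \emph{nodes}. The \emph{children} of a node are the nodes that extend it by one entry, so they have distinct last entries. Each vertex is the last entry of at most $2^d$ nodes.

\emph{Pruning.}
We proceed as in the $\Delta$-system method~\cite{Fur83}. Let $\cA$ initially consist of all hyperedges of size $m$, and let $G'$ have no edges. A node is \emph{alive} if it is an initial segment of $\kappa(E)$ for some $E\in\cA$. Repeat the following as long as some alive node $\nu$ of length less than $s$ has fewer than $b$ alive children. In $G'$, join the last entry of $\nu$ to the last entry of each alive child. Then remove from $\cA$ every $E$ for which $\kappa(E)$ begins with $\nu$.

Each removed hyperedge contains an edge of $G'$, and no node is treated twice. So in $G'\subseteq G$, each vertex has at most $d$ earlier neighbors and at most $2^db$ later neighbors. It remains to prove that $\cA$ ends up empty.

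\emph{Finding a tree.}
If it does not, then every alive node of length less than $s$ has at least $b$ alive children. Assign a node $\nu_z$ to each vertex $z$ of $T_s$, as follows. The root gets an alive node of length $1$. Every other $z$ gets a uniformly random alive child of the node of its parent, using fresh randomness. Let $\varphi(z)$ be the last entry of $\nu_z$. Fix in advance, for each alive node of length $s$, a hyperedge of $\cA$ that has this node as its sequence. For a leaf $\ell$, let $E_\ell$ be the hyperedge fixed for $\nu_\ell$. It contains $\varphi(z)$ for every $z$ on the path from the root to $\ell$.

Suppose $z$ is not on this path. Condition on all choices outside the subtree of $z$. This determines $E_\ell$, while $\varphi(z)$ is uniform on at least $b$ vertices. Thus $\Pr[\varphi(z)\in E_\ell]\le m/b$. There are at most $s^{2s}$ pairs $(z,\ell)$, so in some outcome none of these events occurs.

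In that outcome $\varphi$ is injective. Indeed, two vertices on a common root-to-leaf path are mapped to different entries of one clique. If $z$ and $z'$ are on no common path, take a leaf $\ell$ in the subtree of $z'$; then $E_\ell$ contains $\varphi(z')$ but not $\varphi(z)$. Moreover, the trace of each $E_\ell$ on the image of $\varphi$ is exactly the image of the path to $\ell$. So $\FF$ contains $P_s$, a contradiction.
\end{proof}

\subsection{The Case with Bounded Degree}

We first replace the hitting graphs by large sets with bounded overlap.

\begin{lem}\label{lem:clusters}
Suppose that every trace of $H$ has a $t$-hitting graph of maximum degree at most $\Delta$, where $\Delta\ge1$. There are $r$ and $\eta>0$, depending only on $t$ and $\Delta$, such that for every $M\ge t$ there is a family $\CC$ of vertex sets with these properties:
\begin{enumerate}[(i)]
\item each set in $\CC$ has at most $M$ vertices;
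\item each vertex lies in at most $r$ sets of $\CC$;
\item each hyperedge of size $M$ has more than $\eta M$ vertices in some set of $\CC$.
\end{enumerate}
\end{lem}

\begin{proof}
View the hitting graphs as symmetric digraphs and apply Lemma~\ref{lem:sampling} with $p=t/M$. Put
\[
\alpha=\frac{\eu^{-t}}{2t^2},\qquad\gamma=\frac\alpha2,\qquad L=\frac\Delta\alpha,\qquad r=\Bigl\lceil\frac{2L}\gamma\Bigr\rceil,\qquad\eta=\frac\gamma r.
\]
Let $G$ be the graph of pairs with $x(v,u)\ge\alpha p^2$. Its maximum degree is at most $\Delta/(\alpha p)\le LM$.

Let $E$ be a hyperedge of size $M$. Its ordered pairs have total weight at least $\eu^{-t}$. Those that are not edges of $G$ contribute at most $M^2\alpha p^2=\eu^{-t}/2$, and each of the others contributes at most $p^2$. So $G[E]$ has at least $\gamma M^2$ edges, and therefore has a subgraph of minimum degree at least $\gamma M$.

Call a nonempty set $C$ \emph{dense} if $|C|\le M$ and $G[C]$ has minimum degree at least $\gamma M$. Let $\CC$ be a maximal family of dense sets in which any two share at most $\eta M$ vertices. Then (i) holds. Each hyperedge of size $M$ contains a dense set, which either is in $\CC$ or shares more than $\eta M$ vertices with a set in $\CC$. This gives (iii). If a vertex were in $r$ sets of $\CC$, then its degree in $G$ would be at least
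\[
r\gamma M-\binom r2\eta M>\frac{r\gamma M}2\ge LM,
\]
which is impossible. This gives (ii).
\end{proof}

The coloring is now found by repeated halving with the Local Lemma, a standard scheme for sparse hypergraphs; see for example~\cite{BPRS}.

\begin{thm}\label{thm:linear}
If a shrinkable class $\FF$ has bounded-degree hitting graphs, then $m_\FF(k)=O(k)$.
\end{thm}

\begin{proof}
Let all members have $t$-hitting graphs of maximum degree at most $\Delta$, where $\Delta\ge1$, and let $H=(V,\EE)\in\FF$. If $X$ is shattered, then the hitting graph of $H[X]$ has no independent set of size $t$. So $H$ has VC-dimension at most $\delta=(\Delta+1)(t-1)$. Let $M=Kk$, with the integer $K\ge t$ to be chosen. Take $r,\eta,\CC$ from Lemma~\ref{lem:clusters}, and put
\[
\cA=\CC\cup\{E\cap C:E\in\EE,\ C\in\CC\}.
\]

We claim that there is $s_0\ge512$, depending only on $r$ and $\delta$, with the following property. If $s\ge s_0$ and $X\subseteq V$ has at most $s$ vertices in each $C\in\CC$, then $X$ has a partition $X'\cup X''$ with
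\[
\bigl||A\cap X'|-|A\cap X''|\bigr|\le s^{2/3}\qquad\text{for all }A\in\cA.
\]
Indeed, split $X$ uniformly at random, and take one bad event for each distinct set $A\cap X$. By Hoeffding's inequality, each has probability at most $2\exp(-s^{1/3}/2)$. Each $C\in\CC$ gives rise to at most $(s+1)^\delta+1$ of these sets, so each of them meets at most $rs((s+1)^\delta+1)$ others. The Local Lemma applies when $s$ is large, which proves the claim.

Choose $K\ge\max\{t,s_0,(8/\eta)^3\}$. Let $J=\lceil\log_2k\rceil$ and $s_j=2M/2^j$, so that $s_j>K$ for all $j\le J$. By induction on $j\le J$, we partition $V$ into $2^j$ parts such that every part $X$ satisfies
\begin{equation}\label{eq:balance}
\Bigl||A\cap X|-\frac{|A|}{2^j}\Bigr|\le4s_j^{2/3}\qquad\text{for all }A\in\cA.
\end{equation}
This is trivial for $j=0$. Given~\eqref{eq:balance}, each $C\in\CC$ has $|C\cap X|\le s_j/2+4s_j^{2/3}\le s_j$, since $s_j\ge512$. Split every part by the claim with $s=s_j$. The new error is at most
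\[
\tfrac12\bigl(4s_j^{2/3}+s_j^{2/3}\bigr)=\tfrac52\cdot2^{2/3}s_{j+1}^{2/3}\le4s_{j+1}^{2/3},
\]
as required.

Every hyperedge of size $M$ contains some $A\in\cA$ with $|A|>\eta M$. At step $J$, every part has more than $\eta s_J/2-4s_J^{2/3}\ge0$ vertices of $A$. Merging the $2^J\ge k$ parts into $k$ colors, and using shrinkability, we get $m_\FF(k)\le Kk$.
\end{proof}

\begin{cor}\label{cor:treefree}
If a shrinkable class $\FF$ does not contain some $P_s$, then either $\cbig(\FF)=\infty$ or $m_\FF(k)=O(k)$. In particular, every shrinkable class with $2<\cbig<\infty$ contains all $P_s$.
\end{cor}

\begin{proof}
Combine Theorems~\ref{thm:dichotomy} and~\ref{thm:linear}.
\end{proof}

\subsection{All Unions}

Let $Q_s$ be the hypergraph formed by $s$ disjoint hyperedges of size $s$.

\begin{thm}\label{thm:union}
Let $\FF$ and $\GG$ be shrinkable classes with $m_\FF(2),m_\GG(2)<\infty$. If one of them contains every $P_s$ and the other contains every $Q_s$, then $m_{\FF\vee\GG}(2)=\infty$. In all other cases,
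\[
m_{\FF\vee\GG}(k)\le\max\{m_\FF(k),m_\GG(k)\}+O(k).
\]
\end{thm}

\begin{proof}
Suppose that $\FF$ contains every $P_s$ and $\GG$ contains every $Q_s$. The sibling sets of $T_s$ are disjoint and cover all vertices except the root. A trace of a sufficiently large $Q_{s'}$ therefore has as many vertices as $T_s$ and, after relabeling, has all sibling sets among its hyperedges. So $\FF\vee\GG$ contains the $s$-ary tree hypergraph for every $s$. In any $2$-coloring of it, either some sibling set is monochromatic, or the color of the root can be followed down to a leaf. Hence $m_{\FF\vee\GG}(2)=\infty$.

Next suppose that neither class contains every $P_s$. By Theorem~\ref{thm:dichotomy}, both have bounded-degree hitting graphs, and by shrinkability we may use the same $m$ for both. Taking the union of the two graphs shows that the shrinkable class $\FF\vee\GG$ has bounded-degree hitting graphs too. Theorem~\ref{thm:linear} gives $m_{\FF\vee\GG}(k)=O(k)$.

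In the remaining case, up to symmetry, $\GG$ does not contain some $Q_s$. Let $H\in\FF$ and $H'\in\GG$ have the same vertex set $V$. For $j=1,\dots,k$, take a maximal family of disjoint hyperedges of size $s$ in the trace of $H'$ on $V\setminus(W_1\cup\dots\cup W_{j-1})$, and let $W_j$ be its union. Then $|W_j|<s^2$. A hyperedge of $H'$ of size at least $s^2k$ has at least $s$ vertices in that trace. By shrinkability and maximality, it meets $W_j$. Give $W_j$ the color $j$, and color the remaining vertices polychromatically for the trace of $H$. All hyperedges of size at least $m_\FF(k)+s^2k$ are then polychromatic.
\end{proof}

\begin{rem}
Horizontal strips contain every $Q_s$ and have paths as hitting graphs. So a shrinkable class stays $2$-colorable under every overlay with horizontal strips if and only if it has bounded-degree hitting graphs. For two range families on the same planar point set, only some overlays occur. The positive part of Theorem~\ref{thm:union} still applies to them, but the negative part need not: quadrants and axis-parallel strips can be colored together~\cite{CU}.
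\end{rem}

\section{Points and Lines}\label{sec:lines}

For positive integers $t$ and $n$, let $H_{t,n}$ have the grid
\[
V=\{0,\dots,t-1\}\times\{0,\dots,2tn-1\}
\]
as its vertex set. Its hyperedges are the intersections of $V$ with the lines $y=ax+b$, for integers $0\le a<n$ and $0\le b<tn$. There are $2t^2n$ vertices and $tn^2$ hyperedges. Each hyperedge has size $t$, each vertex has degree at most $n$, and two hyperedges share at most one vertex.

\begin{cor}
For all $q\ge1$ and $h\ge2$ there is a set of $2^{O(qh)}$ points in the plane such that, in every $q$-coloring, some line contains at least $h$ of the points and all points on it have the same color.
\end{cor}

\begin{proof}
Let $t=2qh$ and $n=2tq^24^t+1$. A $t$-hitting digraph of $H_{t,n}$ needs $tn^2>q^24^t|V|$ arcs. By Theorem~\ref{thm:sparse}, $H_{t,n}$ is not $(q,h)$-tame. So some $H_{t,n}[X]_{\ge h}$ is not properly $q$-colorable.
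\end{proof}

For $q=2$ this is tight up to the constant in the exponent, as a random coloring shows. For $\eps$-nets we need an unweighted statement, which follows directly from Lemma~\ref{lem:main}.

\begin{lem}\label{lem:grid}
Let $h\ge2$, $t=4h$ and $n=2^{t+5}$. There is a nonempty set $X\subseteq V$ such that every hitting set of $H_{t,n}[X]_{\ge h}$ has more than $|X|/4$ points.
\end{lem}

\begin{proof}
Otherwise every $X\subseteq V$ has such a hitting set $N_X\subseteq X$ with $|N_X|\le|X|/4$. Apply Lemma~\ref{lem:main} with $I_X=X\setminus N_X$. For a uniformly random $X$,
\[
\sum_v(1-\mu_v)=2\,\mathbb E|N_X|\le\frac{|V|}4.
\]
The degrees are at most $n$ and sum to $t^2n^2=n|V|/2$. Hence
\[
\sum_v\deg(v)\mu_v\ge\frac{n|V|}2-\frac{n|V|}4=\frac{n|V|}4.
\]

Fix a vertex $v$. The hyperedges $E$ through $v$ are disjoint apart from $v$. So the nonempty sets $A\subseteq E-v$, over all such $E$, are distinct, and there are fewer than $n2^{t-1}$ of them. By~\eqref{eq:parseval} and the Cauchy--Schwarz inequality, the sum of $|a_v(A)|$ over these sets is at most $\sqrt{n2^{t-1}}=n/8$. Summing~\eqref{eq:edge} over all hyperedges now gives
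\[
(h-1)tn^2\ge\frac{n|V|}4-\frac{n|V|}8=\frac{t^2n^2}4=htn^2,
\]
a contradiction.
\end{proof}

\begin{thm}\label{thm:lines}
For every sufficiently small $\eps>0$ there is a finite set $P\subset\RR^2$ such that every $\eps$-net of $P$ with respect to lines has at least
\[
\Bigl(\frac1{32}-o(1)\Bigr)\frac1\eps\log_2\frac1\eps
\]
points, where $o(1)$ tends to $0$ with $\eps$.
\end{thm}

\begin{proof}
Let $h$ be the largest integer with $h2^{4h+10}\le1/\eps$, so $h=(1/4-o(1))\log_2(1/\eps)$. Take $t,n,X$ from Lemma~\ref{lem:grid}. Then $|X|\le|V|=h^22^{4h+10}\le h/\eps$.

Let $P$ be the union of $\lfloor h/(\eps|X|)\rfloor$ translates of $X$ by distinct integer multiples of $(0,2tn)$. The translates are disjoint, and $h/(2\eps)<|P|\le h/\eps$. In particular, an $\eps$-net meets every line that contains at least $h$ points of $P$. A line of $H_{t,n}$, translated along with a copy of $X$, meets $P$ only in that copy. By Lemma~\ref{lem:grid}, the net contains more than a quarter of each copy. So it has more than $|P|/4>h/(8\eps)$ points.
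\end{proof}

The same bound holds for strips and for triangles, since thin ones cut out the same subsets of $P$ as lines do. In all three cases it matches the $\eps$-net theorem up to a constant factor.

\section*{Conclusions}

For shrinkable classes, colorability of the large hyperedges is equivalent to the existence of sparse hitting graphs. To prove $\cbig=\infty$ it is therefore enough to show that no sparse graph hits the hyperedges, which can often be done by counting. Without shrinkability, Corollary~\ref{cor:uniform} handles each size separately. We do not know whether one graph of bounded degeneracy can then serve all large sizes at once.

The main problem we leave open is whether $m_\FF(2)<\infty$ always implies $m_\FF(k)=O(k)$. By Corollary~\ref{cor:treefree}, a shrinkable counterexample must contain every $P_s$. By Theorem~\ref{thm:union}, it cannot be the union $\FF\vee\GG$ of two shrinkable classes with linear thresholds.

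\end{document}
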